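\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathsf n}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{standassm}[thm]{Standing assumptions}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Measure rigidity of analytic flows]{Measure rigidity of analytic flows without quantitative non-integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
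We show that a generalized $u$-Gibbs state of a real-analytic flow, in any dimension, is absolutely continuous along a lamination which contains the fast unstable one and is exactly jointly integrable with the weak stable one. For analytic flows this removes from Katz's measure rigidity theorem both the rate of non-integrability and the simplicity of the least positive exponent.

We also construct $C^\infty$ flows which show that, without analyticity, the exponential rate in Katz's theorem cannot be weakened.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the hypotheses of a theorem of A.~Katz~\cite{Katz}, obtained by adapting the method of Eskin and Mirzakhani~\cite{EM} to smooth flows. It says that absolute continuity along fast unstable manifolds forces the SRB property, provided the fast unstable and stable laminations fail to be jointly integrable \emph{at a definite rate}. We show that the rate is superfluous for analytic flows and indispensable for smooth ones.

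\begin{standassm}\label{assm}
$M$ is a closed manifold, $g_t$ is a smooth flow, and $\mu$ is an ergodic invariant probability measure, not carried by a fixed point, such that:
\begin{itemize}
\item there are at least two positive Lyapunov exponents $\lambda_1<\lambda_2<\cdots$, of arbitrary multiplicities, and at least one negative exponent;
\item the exponent zero occurs only in the flow direction.
\end{itemize}
\end{standassm}

Let $W^s,W^u$ be the stable and unstable laminations and $W^{cs}$ the flow saturation of $W^s$. Let $W^{uu}$ be the fast unstable lamination, tangent to the Oseledets spaces with exponents $\ge\lambda_2$. The measure is a \emph{generalized $u$-Gibbs state} if its conditionals on $W^{uu}$ are absolutely continuous, and is \emph{SRB} if its conditionals on $W^u$ are.

Let $\V$ be an invariant measurable lamination with $W^{uu}\subset\V\subset W^u$. Fix measurable partitions $\xi^s,\xi^\V$ with bounded atoms, subordinate to $W^s$ and $\V$, such that $g_t\xi^s$ and $g_{-t}\xi^\V$ increase to the partition into points. Let $\PP_{x,t}$ be the product of the conditional measures of $\mu$ on $(g_t\xi^s)(x)$ and $(g_{-t}\xi^\V)(x)$. For a pair $(y,z)$ in this product put
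\[
D(y,z)=\dist\bigl(\V_\loc(y),W^{cs}_\loc(z)\bigr).
\]
The local manifolds are discs about $y$ and $z$ of a sufficiently small radius, depending measurably on $x$.

\begin{defn}
The lamination $\V$ is \emph{jointly integrable with $W^{cs}$} if $\PP_{x,t}(D=0)\to1$ as $t\to\infty$, for almost every $x$.

The measure $\mu$ is \emph{non-integrable at rate $\vartheta$} if the following holds with $\V=W^{uu}$. For every $\epsilon>0$ there is a set $\mathcal X$ of measure $>1-\epsilon$ such that $\PP_{x,t}(D>e^{-\vartheta(t)})\to1$ as $t\to\infty$, uniformly in those $x\in\mathcal X$ with $g_{\pm t}x\in\mathcal X$.
\end{defn}

Up to the choice of local manifolds, the QNI condition of~\cite{Katz} is non-integrability at some rate $\vartheta(t)=\alpha t$. Katz's theorem states that if $\lambda_1$ is simple, then a generalized $u$-Gibbs state satisfying QNI is SRB. Our main theorem is the following.

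\begin{thm}\label{thm:main}
Let $g_t$ be real-analytic and let $\mu$ be a generalized $u$-Gibbs state satisfying Assumptions~\ref{assm}. There is an invariant measurable lamination $\V$ with analytic leaves, $W^{uu}\subset\V\subset W^u$, such that:
\begin{enumerate}
\item the conditionals of $\mu$ on $\V$ are absolutely continuous;
\item $\V$ is jointly integrable with $W^{cs}$;
\item through almost every $x$ passes an analytic submanifold, tangent to the flow, which meets $W^u(x)$ locally in $\V(x)$ and contains $\V_\loc(y)$ with $\PP_{x,t}$-probability tending to $1$.
\end{enumerate}
\end{thm}

If $\lambda_1$ is simple then $\V$ is $W^{uu}$ or $W^u$, which gives an exact dichotomy.

\begin{cor}\label{cor:simple}
If moreover $\lambda_1$ is simple, then $\mu$ is SRB or $W^{uu}$ is jointly integrable with $W^{cs}$.
\end{cor}

Both statements apply to analytic diffeomorphisms, by suspension. One would like to have Corollary~\ref{cor:simple} for $C^\infty$ flows. It is false, and no rate weaker than Katz's is sufficient.

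\begin{thm}\label{thm:example}
Suppose $\vartheta(t)/t\to\infty$. There is a $C^\infty$ flow on a closed $5$-manifold with a generalized $u$-Gibbs state which satisfies Assumptions~\ref{assm}, has simple Lyapunov spectrum, is non-integrable at rate $\vartheta$, and is not SRB.
\end{thm}

These flows have singularities. We do not know whether Corollary~\ref{cor:simple} holds for all $C^\infty$ \emph{Anosov} flows.

Katz's theorem has been developed in two directions. Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFRH} obtain extra invariance for much more general families of leaves, again under a QNI hypothesis. For $C^\infty$ diffeomorphisms in dimension three, Eskin, Potrie and Zhang~\cite{EPZ} show that the failure of QNI gives joint integrability up to every finite order. Exact joint integrability has been reached for uniformly partially hyperbolic maps in dimension three under global hypotheses: see Alvarez, Leguil, Obata and Santiago~\cite{ALOS}, Leguil, Xu and Zhang~\cite{LXZ}, and the work of Avila, Crovisier, Eskin, Potrie, Wilkinson and Zhang on $\mathbb T^3$ described in~\cite{LXZ}. Theorem~\ref{thm:main} assumes no uniform hyperbolicity, no dominated splitting, and nothing about the support of $\mu$.

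Without a rate there is no bound on the stopping time in the Eskin--Mirzakhani scheme, and our proof does not use Katz's theorem. As in~\cite{BQ,EM,Katz} we compare conditional measures at stably related points, but we use the comparison to bound an entropy. This shows that $D$ vanishes to infinite order and produces a formal integral manifold along each leaf of $\V$. The formal manifold converges for a dynamical reason. The flow shrinks its radius of convergence, while plurisubharmonicity prevents that radius from varying much along a leaf, so divergence would contradict recurrence.

Several ingredients have earlier sources. Quotient conditional measures appear in~\cite{EM,Katz,ALOS}, and algebraic closures of stable conditionals in~\cite{EM,BEFRH}. Expansions of stable leaves along an unstable leaf are the templates of~\cite{TZ,EPZ}. Approximate independence of past and future underlies~\cite{BPS}, and the summation of entropy over scales follows~\cite{Hochman}.

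\subsection*{Organization of the paper}
In \S\ref{sec:background} we pass to a uniformly hyperbolic return map, and in \S\ref{sec:cond} we construct $\V$. In \S\ref{sec:exp} we define expansions of analytic functions of leaves and give an entropy criterion for their vanishing, which is verified in \S\ref{sec:entropy}. Theorem~\ref{thm:main} is proved in \S\ref{sec:endgame} and Theorem~\ref{thm:example} in \S\ref{sec:example}.

\section{Background from smooth dynamics}\label{sec:background}

Until \S\ref{sec:example} we assume the hypotheses of Theorem~\ref{thm:main}.

\subsection{A cross-section}
Let $p,k,q$ be the dimensions of $E^{uu},E^{\lambda_1},E^s$. Write points of $\C^p\times\C^k\times\C^q$ as $(u,c,s)=(v,s)$. Let $B(r)$ denote a complex ball about $0$, and call $B(10)\times B(10)$ \emph{the box}. Put $\varepsilon=10^{-3}$.

A \emph{stable graph} is a holomorphic map $\sigma:B(3)\to\C^{p+k}$ of sup norm $<1$, identified with the set $v=\sigma(s)$. A \emph{marked graph} is a holomorphic map $X=(w,b):B(3)\to\C^q\times\C^k$ of sup norm $<1$. It stands for the set $s=w(v)$ together with the function $\alpha_X=c+b(v)/10$ on it. Each kind of graph forms the unit ball of a Banach space. A marked graph and a stable graph meet in a single point $X\cap\sigma$, which is holomorphic in both.

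\begin{prop}\label{prop:model}
There are an analytic transversal $\Sigma$ with coordinates $(u,c,s)$ and a set $K\subset\Sigma$ of positive transverse measure with the following properties. Let $T$ be the first return map to $K$, $R$ the return time and $\nu$ the induced probability measure. There are countably many complexified Poincar\'e maps $f_a$ from subsets of the box to the box, with $Tx=f_{a(x)}(x)$, such that:
\begin{enumerate}
\item[(a)] $f_a^{-1}$ takes each stable graph $\sigma$ to a stable graph $G^s_a\sigma$.
\item[(b)] $f_a$ takes each marked graph $X$ to a marked graph $X'=G^u_aX$, and $\alpha_{X'}\circ f_a-\rho_a(X)\alpha_X$ is constant for a matrix $\rho_a(X)\in GL_k(\C)$.
\end{enumerate}
The maps $G^s_a,G^u_a,\rho_a$ are holomorphic. The new graphs are defined over $B(10)$, have norm $\le\varepsilon$ there, and come from the parts of the old graphs over $B(\varepsilon)$. Moreover:
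\begin{enumerate}
\item[(c)] $\|\rho_{a(x)}^{\pm1}\|\le e^{CR(x)}$, and $f_{a(x)}^{\pm1}$ extend to the $e^{-CR(x)}$-neighborhoods of their domains with derivatives at most $e^{CR(x)}$.
\item[(d)] The symbol $a(x)$ has finite entropy.
\item[(e)] Typical points on the same weak stable (unstable) leaf have the same forward (backward) itinerary, up to a shift and finitely many symbols.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi_i$ be the Oseledets projections and $\chi_i$ their exponents. For a small $\epsilon_0>0$ put
\[
\mathfrak p(x)=\sup_{i,t,t'}e^{-\epsilon_0(|t|+|t'|)-\chi_it'}\|Dg_{t'}\Pi_i(g_tx)\|\ge1 .
\]
This function controls the Lyapunov charts~\cite{BP}. In complex charts whose size is a fixed negative power of $\mathfrak p$, the Poincar\'e maps between transversals at $g_nx$ and $g_{n+1}x$ are holomorphic and $C^2$-close to block diagonal linear maps. The Oseledets splitting is continuous on the sets $\{\mathfrak p\le c_0\}$.

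Take $c_0$ large and a non-periodic point $x_0$ in the support of $\mu|_{\{\mathfrak p<c_0-1\}}$. Choose $\Sigma$ through $x_0$, with coordinate axes tangent to $E^{uu},E^{\lambda_1},E^s$, scaled so that the box has small diameter $\delta_1$. Let
\[
K=\{x\in\Sigma:\mathfrak p(x)\le c_0,\ \dist(x,x_0)\le\delta_2\},\qquad \delta_2\ll\delta_1 .
\]
Then $\inf R\to\infty$ as $\delta_2\to0$. Let $f_{a(x)}$ be the Poincar\'e map along the orbit from $x$ to $Tx$, on the points of the box which stay in the charts and end in the box. Define $\alpha_{X'}$ as the affine image of $\alpha_X\circ f_a^{-1}$ with $\alpha_{X'}(0)=0$ and $\partial_c\alpha_{X'}(0)=I$.

Each step has bounded derivatives, which gives (c). By the usual graph transform estimates, the images of graphs approach the stable or unstable manifolds of the orbit exponentially fast, and the fibers of $\alpha_X$ approach fast unstable leaves. In the box, all these are as close to the coordinate directions as we wish. For (a) and (b) it remains to see that $\partial_c\alpha_{X'}$ is close to $I$. This matrix compares, along two orbits, the products of the derivatives on $T(\text{graph})/T(\text{fiber})$. Each factor is conformal up to $e^{C\epsilon_0}$. At $m$ steps before the end, the two orbits are $C\delta_1e^{-(\lambda_1-C\epsilon_0)m}$-close, and the two tangent plane fields have Lipschitz constant $O(1+\delta_1^{-1}e^{-c(R-m)})$. Summing over $m$ gives $\partial_c\alpha_{X'}=I+O(\delta_1+Re^{-c'R})$ with $c'>0$.

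Two returns with nearly equal times at most $t$, starting at $e^{-Ct}$-close points, have the same symbol. So at most $Ce^{C't}$ symbols occur on $\{R\le t\}$. Since $R$ is integrable, (d) follows.

For (e), let $y\in W^s(x)$, with both points regular. For small $\delta$, the Oseledets flags at $g_tx$ and $g_ty$ are approximated exponentially well by the singular subspaces of $Dg_{\pm\delta t}$. Hence they are exponentially close to each other. By regularity, only times $o(t)$ matter in the suprema defining $\mathfrak p(g_tx)$ and $\mathfrak p(g_ty)$, so these numbers are exponentially close as well. For Lebesgue almost every $(c_0,\delta_2)$, the Borel--Cantelli lemma shows that at the $n$-th crossing of $\Sigma$ by a typical orbit, $\mathfrak p$ and $\dist(\cdot,x_0)$ eventually differ from $c_0$ and $\delta_2$ by at least $n^{-2}$. So the two orbits eventually enter $K$ at corresponding crossings, and with the same symbols. The backward statement is symmetric.
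\end{proof}

\subsection{Itineraries}
The \emph{future} of $x$ is $(a(T^nx))_{n\ge0}$ and its \emph{past} is $(a(T^nx))_{n<0}$. By Cauchy's estimates, $n$ successive graph transforms have image of diameter at most $2^{-n}$. Thus the future determines a stable graph $\sigma_x$, the past determines a marked graph $X(x)$, and $x=X(x)\cap\sigma_x$. These are the local stable and unstable manifolds, projected to $\Sigma$ and complexified.

Let $\zeta$ be the partition of $K$ by futures, $\zeta_n=T^n\zeta$, and $\nu^\zeta_x$ the conditional measure on $\zeta(x)$. By (e), each local stable leaf contains only countably many atoms of $\zeta$, up to a null set. So $\nu^\zeta_x$ is the normalized restriction of the leafwise measure to $\zeta(x)$. The same holds for pasts.

Since the symbols generate, we have the following fact. If $\phi$ is a measurable map from $K$ to a separable metric space, then
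\begin{equation}\label{eq:lusin}
\dist(\phi(x),\phi(x'))\to0\quad\text{in probability as }n\to\infty,
\end{equation}
uniformly over couplings in which $x,x'$ have law $\nu$ and share the symbols in $[-n,n)$. We write $H$ for entropy and $I$ for mutual information.

\begin{lem}\label{lem:resample}
Let $(x,z)$ be a random pair, with $z$ of law $\nu$. Sample $z_N$ from $\nu$ conditioned on the symbols of $z$ in $[-N,\sqrt N)$, and otherwise independently of $(x,z)$. Then $I(\text{future of }z_N\,;\,x)=o(N)$. The same holds with past and future exchanged.
\end{lem}

\begin{proof}
The information is at most
\[
I(a_{[0,\infty)};a_{[-N,\sqrt N)})\le O(\sqrt N)+H(a_{[-N,0)})-Nh_\nu(T)=o(N).\qedhere
\]
\end{proof}

\section{Conditional measures}\label{sec:cond}

\subsection{Construction of $\V$}
Put $\alpha_x=\alpha_{X(x)}-\alpha_{X(x)}(x)$ and $\rho(x)=\rho_{a(x)}(X(x))$, so that $\alpha_{Tx}\circ f_{a(x)}=\rho(x)\alpha_x$. This identity extends $\alpha_x$ to an analytic submersion $W^u(x)\to\R^k$ whose fibers are the leaves of $W^{uu}$. All exponents of the cocycle $\rho$ equal $\chi=\lambda_1\int R\,d\nu>0$.

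Let $J$ be the Jacobian of $g_1$ along $W^{uu}$. By the density formula (\cite[Corollary 6.1.4]{LY}, whose proof applies to $W^{uu}$), the leafwise measures on $W^{uu}$ have densities $\prod_{n\ge1}J(g_{-n}x)/J(g_{-n}\,\cdot\,)$. This product converges on all of $W^u(x)$. It therefore gives volumes $\mathrm{vol}_c$ on the fibers $\alpha_x^{-1}(c)$ which are canonical up to one common factor. The leafwise measure on $W^u(x)$ is $\int\mathrm{vol}_c\,d\tilde m_x(c)$, for a Radon measure $\tilde m_x$ on $\R^k$ with $0$ in its support. We regard such measures up to scalars. Then $\tilde m_{Tx}=\rho(x)_*\tilde m_x$, and points with the same past have measures which differ by a translation.

Let $\mathfrak g_x\subset\mathfrak{gl}_k\oplus\R^k$ be the Lie algebra of the group of affine maps preserving $\tilde m_x$ up to scalars. Put
\[
F(x)=\mathfrak g_x\cap\R^k,\qquad \V(x)=\alpha_x^{-1}(F(x)).
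\]
The space $F(x)$ is equivariant and depends only on the past. Translations in $F(x)$ multiply $\tilde m_x$ by the exponential of an equivariant linear functional, which vanishes by recurrence since $\chi>0$. So $\tilde m_x$ is $F(x)$-invariant. Extending $\V$ to $M$ by the flow, we obtain part (1) of Theorem~\ref{thm:main}.

Let $d=k-\dim F$. Choose a linear map $\pi_x:\R^k\to\R^d$ with kernel $F(x)$, isometric on $F(x)^\perp$ and depending measurably on the past. Let $m_x$ be the quotient measure on $\R^d$, let $r_j(x)\in GL_d(\R)$ be the $j$-step quotient cocycle, and put $\beta(x)=\pi_x\alpha_{X(x)}(x)$. Then $\beta$ is bounded, and
\begin{equation}\label{eq:m}
m_{T^jx}=r_j(x)_*m_x,\qquad m_z=\bigl(\,\cdot+\beta(x)-\beta(z)\bigr)_*m_x
\end{equation}
when $z$ has the same past as $x$.

Let $\eta$ be the partition by the past and the value of $\beta$, and let $\eta_n=T^{-n}\eta$. The measure $\nu^\eta_x$ is absolutely continuous on $\V(x)$, and $\eta_n$ is obtained from $\eta$ by specifying the symbols in $[0,n)$.

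\begin{lem}\label{lem:finite}
For almost every $x$ and every compact set $\mathcal C$ of invertible affine maps of $\R^d$, the set $\{h(0):h\in\mathcal C,\ h_*m_x=m_x\}$ is finite.
\end{lem}

\begin{proof}
The Lie algebra of the stabilizer of $m_x$ is an equivariant subspace of $\mathfrak{gl}_d\oplus\R^d$. The two summands have exponents $0$ and $\chi$, so it splits accordingly. It contains no translation, by the definition of $F$. Hence the identity component of the stabilizer fixes $0$, and $\mathcal C$ meets only finitely many components.
\end{proof}

\subsection{Stable holonomy}
For a marked graph $X$, let $\rho^n_x(X)$ be the product of the matrices $\rho_a$ obtained by transforming $X$ along the first $n$ symbols of $x$.

\begin{lem}\label{lem:hol}
For almost every $x$ the limit $H_x(X)=\lim_n\rho_x^n(X)^{-1}\rho_x^n(X(x))$ exists. It is holomorphic in $X$ and bounded, with bounded inverse. For $\nu_x^\zeta$-almost every $y$ we have $F(y)=H_x(X(y))F(x)$.
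\end{lem}

\begin{proof}
The $n$-th factors of the two products have ratio $I+O(2^{-n}e^{CR(T^nx)})$. Also $R(T^nx)=o(n)$, and $\rho^n_x(X(x))$ is conformal up to $e^{o(n)}$. This gives the first two assertions.

The last is a case of Ledrappier's invariance principle~\cite{Led}. We give an argument in the style of~\cite{GR}, which needs no integrability of $H_x$. The holonomies identify the fibers over each atom of $\zeta$. After a measurable change of bases, $\rho$ is therefore $\zeta$-measurable, and we must show that $F$ is. Passing to an exterior power, assume that $F$ is a line. Its essential span $\mathcal L(x)$ over $\zeta(x)$ satisfies $\rho(x)\mathcal L(x)\subset\mathcal L(Tx)$, so it is equivariant. Restrict $\rho$ to $\mathcal L$ and normalize $|\det|$ to be $1$. The result is measurably conjugate to an integrable cocycle with zero exponents.

Suppose $\dim\mathcal L>1$. Let $\Lambda$ be a $\zeta$-measurable set of positive measure on which the conditional laws of $F$ lie in a compact family of measures that span $\mathcal L$. The cocycle $A_n$ from $T^{-n}x$ to $x$ sends the law of $F$ on $\zeta(T^{-n}x)$ to its law on $\zeta_n(x)$, which tends to the point mass at $F(x)$. So along the returns of $T^{-n}x$ to $\Lambda$ we have $\|A_n\|\to\infty$, and every limit of $A_n/\|A_n\|$ has $F(x)$ in its image. Hence $\|\phi A_n\|\to\infty$ along these returns, for every functional $\phi$ with $\phi(F(x))\neq0$.

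By the Markov--Kakutani theorem there is an equivariant $\zeta$-measurable family of probability measures on the projective spaces of $\mathcal L^*$. For the resulting invariant measure on pairs $(x,\phi)$, the event that $x\in\Lambda$ and $\phi(F(x))\ne0$ has positive probability. This contradicts the recurrence of real cocycles with zero mean~\cite{Atk}.
\end{proof}

\section{Expansions along leaves}\label{sec:exp}

\begin{defn}
A \emph{contracting system} over $(T,\zeta)$ consists of the unit ball $\D$ of a complex Banach space and holomorphic maps $G_x$ from $\D$ to a fixed compact subset of $\varepsilon\overline\D$. The maps depend measurably on $\zeta(x)$ and lie in a set which is separable for the sup norm. We put $G^n_x=G_{T^{-1}x}\circ\cdots\circ G_{T^{-n}x}$ and $X(x)=\lim_nG^n_x(0)$.
\end{defn}

Everything below applies equally over $(T^{-1},\eta)$. We use three systems:
\begin{itemize}
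\item marked graphs over $(T,\zeta)$;
\item stable graphs over $(T^{-1},\eta)$, with limit point $\sigma_x$;
\item points of the stable leaf over $(T,\zeta)$. Here $\D\subset\C^q$, and $G_x(s)$ is the $s$-coordinate of $f_{a(x)}(\sigma_x(s),s)$.
\end{itemize}

\subsection{Homogeneous functions}
\begin{lem}\label{lem:met}
For almost every $x$ there are finite-dimensional spaces $\Pc_x^\lambda\subset H^\infty(\D)$, indexed by a closed discrete set of weights $\lambda\ge0$, and bounded projections $\psi\mapsto\psi^\lambda$ onto them, with the following properties.
\begin{enumerate}
\item Composition with $G^n_x$ commutes with the projections and maps $\Pc^\lambda_x$ onto $\Pc^\lambda_{T^{-n}x}$, multiplying norms by $e^{-\lambda n+o(n)}$.
\item For some $\lambda'>\lambda$, all large $n$ and all $\psi$, we have $\|(\psi-\psi^{\le\lambda})\circ G^n_x\|\le e^{-\lambda'n}\|\psi\|$.
\item $\Pc_x^{\le\lambda}$ depends only on $\zeta(x)$.
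\item $\Pc_x=\bigoplus\Pc^\lambda_x$ is a graded algebra, $\psi\mapsto\sum\psi^\lambda$ is a homomorphism to its completion, and $\psi^0=\psi(X(x))$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $\psi\mapsto\psi\circ G_x$ have norm $1$, fix the constants, and are compact by the Arzel\`a--Ascoli theorem. Their ranges span a separable closed subspace. On it we use the semi-invertible Oseledets theorem~\cite{GQ}. For a bounded measurable cocycle of compact operators on a separable Banach space, over an invertible ergodic base, it gives finite-dimensional equivariant Oseledets spaces for the finite exponents. These exponents accumulate at most at $-\infty$, and each initial sum of Oseledets spaces has an equivariant closed complement of strictly slower growth. After one pull-back this applies to all of $H^\infty(\D)$, and gives (1) and (2).

On each Oseledets space, $\log|\det|$ is bounded above and has finite averages. So the inverse cocycle is log-integrable, and the growth rates hold in both time directions. It follows that $\psi\in\Pc_x^{\le\lambda}$ if and only if $\psi=\psi_n\circ G^n_{T^nx}$ for functions with $\|\psi_n\|\le e^{\lambda n+o(n)}$. For the ``if'' direction, apply (2) to $\psi_n$ along returns to a set where (2) is uniform. The condition involves only the future, which proves (3).

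A product of elements of weights $\lambda$ and $\tilde\lambda$ lies in $\Pc_x^{\le\lambda+\tilde\lambda}$ by this criterion. It has no component of smaller weight, by (1) and (2). Together with (2), this shows that the expansion is multiplicative. Finally, functions vanishing at $X(x)$ are contracted by $O(2^{-n})$, which gives the formula for $\psi^0$.
\end{proof}

Let $\mathcal I_x\subset\Pc_x$ be the ideal of those $\phi$ with $\phi\circ X=0$ almost everywhere on $\zeta(x)$. Pull-back injects $\mathcal I_x\cap\Pc_x^{\le\lambda}$ into the same space at $T^{-1}x$. By ergodicity its dimension is constant, so it is equivariant and hence graded. Let $\A_x=\Pc_x/\mathcal I_x$, with the quotient norm on each $\A_x^{\le\lambda}$, and let $\widehat\A_x=\prod\A_x^\lambda$.

The \emph{expansion} of $\psi$ at $x$ is the image of $\sum\psi^\lambda$ in $\widehat\A_x$. We call $\psi$ \emph{flat at $x$} if its expansion is zero. By pulling back, both notions extend to holomorphic germs at $X(x)$. A germ vanishing to order $j$ has weights at least $j\log2$, so expansions commute with substitution into analytic functions. By Lemma~\ref{lem:met}(2), if $\psi$ is flat then for every $Q$
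\begin{equation}\label{eq:flat}
|\psi\circ X|\le e^{-Qn}\quad\text{almost everywhere on $\zeta_n(x)$, for all large $n$.}
\end{equation}
By compactness of the unit sphere of $\A_x^{\le\lambda}$, there is $\kappa(x)>0$ with
\begin{equation}\label{eq:spread}
\nu_x^\zeta\bigl(|\phi\circ X|\ge\kappa(x)\|\phi\|\bigr)\ge\kappa(x)\qquad(\phi\in\A_x^{\le\lambda}).
\end{equation}

Let $\mm\subset\A_x$ be the ideal spanned by the positive weights. It is the kernel of evaluation at $x$.

\begin{lem}\label{lem:free}
For almost every $x$, any homogeneous elements which form a basis of $\mm/\mm^2$ generate $\A_x$ freely. If $\A'\subset\A_x$ is a finitely generated subalgebra depending measurably on $\zeta(x)$, and $\mm'=\mm\cap\A'$, then $\mm'/\mm'^2\to\mm/\mm^2$ is almost surely injective.
\end{lem}

\begin{proof}
A nonzero $\phi\in\A_x$ is nonzero almost everywhere on $\zeta(x)$. Indeed, by~\eqref{eq:spread} its zero set has density at most $1-\kappa(T^{-n}y)$ in $\zeta_n(y)$. By recurrence this does not tend to $1$, for almost every $y$.

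So $\A_x$ is an integral domain. It is the union of the algebras $\A_j$ generated by $\A_x^{\le j}$, which depend only on $\zeta(x)$. Any given proper subvariety of $\operatorname{Spec}\A_j$ is avoided by almost every point of the atom. By generic smoothness, almost every $x$ is a smooth point of each $\operatorname{Spec}\A_j$, and the dominant maps $\operatorname{Spec}\A_j\to\operatorname{Spec}\A'$ are submersions there. This proves the second assertion. It also shows that elements which are independent modulo $\mm^2$ are algebraically independent. A homogeneous basis generates $\A_x$ by induction on the weight.
\end{proof}

\subsection{The closure of the stable conditional}\label{sub:L}
Consider the third system, and mark its objects by a superscript $L$. By Proposition~\ref{prop:model}(c), the derivative of $G^n_x$ along the orbit has inverse of norm $e^{O(n)}$. So for large $\lambda$, the function $\psi-\psi^{\le\lambda}$ has zero differential at $x$. Hence $\Pc_x^L$ contains homogeneous local coordinates at $x$. Comparing expansions shows that $\Pc^L_x$ is the polynomial ring in these coordinates.

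By Lemma~\ref{lem:free}, $\A^L_x$ is the polynomial ring in some of them, say $\tau_1,\dots,\tau_l$. Thus $\mathcal I^L_x$ cuts out a germ of complex submanifold $L(x)\subset\sigma_x$ with coordinates $\tau$, and generates its ideal. The family $L$ is equivariant and invariant under complex conjugation. Almost every $y\in\zeta(x)$ close to $x$ lies on $L(x)$.

Composition with $X\mapsto X\cap\sigma_x$ embeds $\A^L_x$ in the algebra $\A_x$ of the system of marked graphs, preserving weights. By Lemma~\ref{lem:free}, the $\tau_i$ extend to a set of free homogeneous generators of $\A_x$. Sending the other generators to zero gives a homomorphism
\begin{equation}\label{eq:Theta}
\Theta:\widehat\A_x\to\C[[\tau]],\qquad\Theta(\tau_i)=\tau_i .
\end{equation}

\subsection{A criterion for flatness}
Fix $\kappa>0$ and $\ell\ge1$. Call $n$ a \emph{test time at level $\theta$} for $(\psi,x)$ if the atoms of $\zeta_{n+\ell}$ on which $|\psi\circ X|>\theta$ almost everywhere fill a proportion at least $\kappa$ of $\zeta_n(x)$. For fixed $\psi$ this depends only on $\zeta_n(x)$.

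\begin{lem}\label{lem:test}
Given $\lambda,\delta>0$, there are $\kappa,\ell$ and sets $K_n$, with $\nu(K_n)>1-\delta$ for large $n$, such that the following holds. Suppose $x\in K_n$, $\|\psi\|\le1$, and $\psi^{\le\lambda}$ has norm at least $\delta$ in $\A_x$. Then $n$ is a test time at level $e^{-(\lambda+1)n}$.
\end{lem}

\begin{proof}
Let $K_n$ consist of the $x$ for which Lemma~\ref{lem:met}(1),(2) hold with uniform constants and $\kappa(T^{-n}x)\ge\kappa$. The class $\phi$ of $\psi^{\le\lambda}\circ G^n_x$ has norm at least $e^{-\lambda n-o(n)}$, so the rest of $\psi\circ G^n_x$ is $o(\|\phi\|)$. The oscillation of $\phi\circ X$ on an atom of $\zeta_\ell$ is $O(2^{-\ell}\|\phi\|)$. Take $\ell$ large and apply~\eqref{eq:spread} at $T^{-n}x$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $x$ have law $\nu$, and let $\psi_N,\psi$ be random elements of a bounded separable subset of $H^\infty(\D)$. Suppose that $\psi_N\to\psi$ in probability, and that for some $c>0$
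\[
I(\psi_N;x\mid\zeta(x))=o(N),\qquad \PP\bigl(|\psi_N(X(x))|\le e^{-cN}\bigr)\to1 .
\]
Then $\psi$ is almost surely flat at $x$.
\end{prop}

\begin{proof}
We may assume that all norms are at most $1$. If the conclusion fails, there are $\lambda,\delta$ such that, for large $N$, the norm of $\psi_N^{\le\lambda}$ in $\A_x$ is at least $\delta$ with probability $4\delta$ or more. Let $\mathcal E_N$ be the event that $|\psi_N(X(x))|\le e^{-cN}$ and that there are at least $c_1N$ test times at level $e^{-cN}$, where $c_1=c/(3\lambda+3)$. Apply Lemma~\ref{lem:test} and Markov's inequality to the times $n\le cN/(\lambda+1)$. This gives $\PP(\mathcal E_N)\ge\delta$ for large $N$.

Let $\PP'$ be the coupling in which $\psi_N$ and $x$ are conditionally independent given $\zeta(x)$. Fix $\psi_N$ and $\zeta(x)$, and reveal the atoms $\zeta_n(x)$ successively. At each test time, the next $\ell$ steps rule out $\mathcal E_N$ with probability at least $\kappa$. Hence $\PP'(\mathcal E_N)\le(1-\kappa)^{c_1N/\ell-1}$. The relative entropy of $\PP$ with respect to $\PP'$ is $o(N)$, so
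\[
\PP(\mathcal E_N)\le\frac{o(N)+\log2}{-\log\PP'(\mathcal E_N)}\longrightarrow0,
\]
a contradiction.
\end{proof}

\section{Entropy estimates}\label{sec:entropy}

For a stable graph $\sigma$ put
\[
\Delta(y,\sigma)=\pi_y\alpha_{X(y)}(X(y)\cap\sigma)-\beta(y).
\]
This measures the failure of $\sigma$ to meet $\V(y)$. If $d=0$ it vanishes identically.

\begin{prop}\label{prop:entropy}
For almost every $x$ and $\nu^\zeta_x$-almost every $y$, the function $\Delta(y,\cdot)$ is flat at $x$ in the system of stable graphs.
\end{prop}

\begin{proof}
Resample $y$ as in Lemma~\ref{lem:resample}, keeping the symbols in $[-\sqrt N,N)$, and call the result $y'$. Then $x$ and $y'$ share the symbols in $[0,N)$. Let $\mathcal G$ consist of $\eta(x)$ and the past of $y'$, so that $I(\mathcal G;x\mid\eta(x))=o(N)$. We show that $\mathcal G$ nearly determines $\beta(y')$.

On $GL_d(\R)$ use the pseudometric $\log\max(\|r'r^{-1}\|,\|rr'^{-1}\|)$, and let $\langle r\rangle$ be a nearest point to $r$ in a maximal $1$-separated set. With integer parts taken coordinatewise, put
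\[
Y_j=\bigl(\langle r_j(x)\rangle,\ \langle r_j(y')\rangle,\ \lfloor\langle r_j(y')\rangle\beta(y')\rfloor\bigr).
\]
We claim that
\begin{equation}\label{eq:claim}
H(Y_N\mid\mathcal G)=o(N).
\end{equation}

The distance from $r_\ell$ to $e^{\chi\ell}I$ has mean $o(\ell)$, and balls contain at most exponentially many points of the separated set. So the first two entries of $Y_{j+\ell}$ have entropy $o(\ell)$ given $Y_j$, uniformly in $j$. Given these entries and $Y_j$, the third entry has at most
\begin{equation}\label{eq:trivial}
C\bigl(1+\|\langle r_{j+\ell}(y')\rangle\langle r_j(y')\rangle^{-1}\|\bigr)^d
\end{equation}
possible values. We improve this bound outside an event of small probability.

Consider two outcomes $(x,y')$ and $(\hat x,\hat y')$ with the same $\mathcal G$ and $Y_j$. By~\eqref{eq:m},
\begin{equation}\label{eq:two}
\begin{gathered}
m_{T^j\hat x}=g_*m_{T^jx},\qquad m_{T^j\hat y'}=h_*m_{T^jy'},\\
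h^{-1}(0)=r_j(y')\bigl(\beta(\hat y')-\beta(y')\bigr),
\end{gathered}
\end{equation}
where $g$ is linear, $h$ is affine, and both lie in a fixed compact set $\mathcal C$. Normalize Radon measures against a continuous bump function which is positive on a large ball, and metrize the vague topology. Let $Z_\delta(m)$ be the set of points $h^{-1}(0)$, $h\in\mathcal C$, for which there are a linear $g\in\mathcal C$ and a measure $m'$ with
\[
\dist(m',m)\le\delta,\qquad\dist(g_*m',h_*m)\le\delta .
\]
By Lemma~\ref{lem:finite}, $Z_0(m_x)$ is almost surely finite. By compactness, $Z_\delta(m)$ enters any given neighborhood of $Z_0(m)$ as $\delta\to0$.

Fix $\epsilon>0$. Choose in turn $k_0$ large, $\ell$ large, $\delta$ small and $j_0$ large. By~\eqref{eq:lusin}, for $j_0\le j\le N-j_0$ the following three conditions hold with probability at least $1-\epsilon$:
\begin{itemize}
\item $\|r_\ell(T^jy')\|\le e^{2\chi\ell}$;
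\item $Z_\delta(m_{T^jy'})$ is covered by $k_0$ balls of radius $e^{-2\chi\ell}$;
\item $\dist(m_{T^jx},m_{T^jy'})\le\delta$.
\end{itemize}
Call such outcomes good. If both outcomes in~\eqref{eq:two} are good, then $h^{-1}(0)\in Z_\delta(m_{T^jy'})$. Fixing the first and varying the second, we see that on good outcomes, given also $\mathcal G$, the bound~\eqref{eq:trivial} can be replaced by $Ck_0$. Since $\ell^{-1}\log^+\|r_\ell\|\to\chi$ in $L^1$, we obtain
\[
H(Y_{j+\ell}\mid Y_j,\mathcal G)\le o(\ell)+\log(Ck_0)+C\epsilon\ell\le C'\epsilon\ell .
\]
The variable $Y_0$ and the blocks near the two ends of $[0,N]$ contribute a bounded amount. Summing over blocks proves~\eqref{eq:claim}.

Now $Y_N$ determines a bounded vector $\beta_N$ with $|\beta_N-\beta(y')|\le C\|r_N(y')^{-1}\|$. Put
\[
\psi_N(\sigma)=\pi_{y'}\alpha_{X(y')}(X(y')\cap\sigma)-\beta_N .
\]
This is a function of $(\mathcal G,Y_N)$, so $I(\psi_N;x\mid\eta(x))=o(N)$. It converges to $\Delta(y,\cdot)$ in probability, by~\eqref{eq:lusin}. Finally $\psi_N(\sigma_{y'})=\beta(y')-\beta_N$ and $\|\sigma_x-\sigma_{y'}\|\le2^{-N}$. So $\psi_N(\sigma_x)$ is exponentially small with probability tending to $1$, and Proposition~\ref{prop:criterion} applies.
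\end{proof}

We now fix $z\in\eta(x)$ and vary the marked graph. Put
\[
\theta_z(X)=H_x(X)^{-1}\bigl(\alpha_X(X\cap\sigma_z)-\alpha_X(X\cap\sigma_x)\bigr).
\]

\begin{prop}\label{prop:flat}
For almost every $x$ and $\nu_x^\eta$-almost every $z$, the following functions are flat at $x$ in the system of marked graphs:
\begin{enumerate}
\item $\pi_x\theta_z$;
\item $X\mapsto\phi(X\cap\sigma_z)$, for every $\phi\in\mathcal I^L_z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Given $x$, choose $y\in\zeta(x)$ and $z\in\eta_n(x)$ independently. By Proposition~\ref{prop:entropy} and~\eqref{eq:flat}, $e^{Qn}\Delta(y,\sigma_z)\to0$ in probability, for every $Q$. We have $\Delta(T^ny,\sigma_{T^nz})=r_n(y)\Delta(y,\sigma_z)$. Applying $T^n$, we get the same convergence for $y\in\zeta_n(x)$ and $z\in\eta(x)$. By Lemma~\ref{lem:hol}, $|\pi_x\theta_z(X(y))|\le C(x)|\Delta(y,\sigma_z)|$. By Lemma~\ref{lem:test}, such decay is possible only if $\pi_x\theta_z$ is almost surely flat.

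(2) It suffices to treat one measurable choice $\phi_z\in\mathcal I_z^L$, of norm at most $1$ and depending only on $\zeta(z)$. Put $\psi_z(X)=\phi_z(X\cap\sigma_z)$. First let $x,z$ be conditionally independent given a common past, and resample $z$ as in Lemma~\ref{lem:resample}. Then $\psi_{z_N}\to\psi_z$ in probability, and $I(\psi_{z_N};x\mid\zeta(x))\le I(\psi_{z_N};x)=o(N)$. Also $\psi_{z_N}(X(z_N))=0$ and $\|X(x)-X(z_N)\|\le2^{-N}$. By Proposition~\ref{prop:criterion}, $\psi_z$ is flat at $x$.

The functions flat at $x$ form a closed set. It therefore contains the support of the law of $\psi_z$ conditioned on the past of $x$. For almost every $z$, the function $\psi_z$ lies in this support for its own past. So the conclusion holds for every coupling of $\nu$ with itself in which the pasts agree, and in particular for ours.
\end{proof}

\section{Endgame}\label{sec:endgame}

\subsection{The formal integral manifold}
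Here $\V(x)$ denotes the local leaf, projected to $\Sigma$ and complexified. A \emph{formal function} along an open set $U\subset\V(x)$ is a power series in the normal coordinates whose coefficients are holomorphic on $U$. A \emph{formal submanifold} along $U$ is defined locally by formal functions which vanish on $U$ and have independent differentials.

Fix a typical $x$. For $\omega=(u,c')\in\C^p\times F(x)_\C$ close to $\omega_x=(u(x),0)$, let $\Gamma(X,\omega)$ be the point of the marked graph $X$ with first coordinate $u$ at which
\[
\alpha_X=\alpha_X(X\cap\sigma_x)+H_x(X)c' .
\]
By Lemma~\ref{lem:hol}, $\Gamma(X(y),\cdot)$ parametrizes a piece of $\V(y)$ for almost every $y\in\zeta(x)$. Let $\widehat\Gamma(\omega)$ be the expansion of $\Gamma(\cdot,\omega)$ at $x$. Its homogeneous components are holomorphic in $\omega$.

For a typical $z\in\eta(x)$ close to $x$, let $\hat p_z$ be the expansion of $X\mapsto X\cap\sigma_z$. By Proposition~\ref{prop:flat}, $\hat p_z$ satisfies the equations of $L(z)$, and
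\begin{equation}\label{eq:incidence}
\hat p_z=\widehat\Gamma(\hat\omega_z).
\end{equation}
Here $\hat\omega_z$ is the expansion of $(u(X\cap\sigma_z),\theta_z(X))$. Its constant term is the parameter $\omega_z$ of $z$ in $\V(x)$.

\begin{lem}\label{lem:unique}
Let $U\subset\V(x)$ be a connected open set close to $x$, and let $\phi$ be a formal function along $U$. If $\phi$ vanishes on $L(z)$ for a set of $z\in U$ of positive $\nu^\eta_x$-measure, then $\phi\circ\widehat\Gamma=0$ over $U$.
\end{lem}

\begin{proof}
Otherwise let $\phi_\lambda(\omega)$ be the nonzero component of least weight. By~\eqref{eq:incidence} we have $\phi(\widehat\Gamma(\hat\omega_z))=0$, and hence $\phi_\lambda(\omega_z)=0$. So the holomorphic function $\phi_\lambda$ vanishes on a set of real points of positive Lebesgue measure, which is impossible.
\end{proof}

\begin{prop}\label{prop:formal}
For almost every $x$ there is a formal submanifold $\widehat S_x$ of dimension $\dim\V+l$, along a neighborhood $U_x$ of $x$ in $\V(x)$, which contains $L(z)$ for $\nu^\eta_x$-almost every $z\in U_x$. For typical $x,x'$ in one atom of $\eta$, the manifolds $\widehat S_x$ and $\widehat S_{x'}$ agree on each connected open subset of $U_x\cap U_{x'}$ of positive measure. Their germs are equivariant.
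\end{prop}

\begin{proof}
Apply~\eqref{eq:Theta} and put $\Phi(\omega,\tau)=\Theta\widehat\Gamma(\omega)$. Then $\Phi(\cdot,0)$ parametrizes $\V(x)$. The formal map $\Theta\hat p_x$ factors through $\Phi$, takes values in $\sigma_x$, and satisfies $\tau_i(\Theta\hat p_x)=\tau_i$. So $\Phi$ is an immersion at $(\omega_x,0)$, and hence at nearby points $(\omega,0)$. Let $\widehat S_x$ be its image.

By~\eqref{eq:incidence}, $\Theta\hat p_z=\Phi(\Theta\hat\omega_z,\tau)$ is a formal immersion of $(\C^l,0)$ into $L(z)$. It therefore parametrizes $L(z)$, and $L(z)\subset\widehat S_x$. By Lemma~\ref{lem:unique}, any formal submanifold which contains $L(z)$ for a set of $z$ of positive measure contains $\widehat S_x$. The remaining assertions follow.
\end{proof}

\subsection{Convergence}
In suitable holomorphic coordinates $(\omega,\tau,\nn)$, the leaf $\V(x)$ is the axis $\tau=\nn=0$, and the formal manifold is
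\begin{equation}\label{eq:graph}
\nn=\sum_{j\ge2}P_j(\omega;\tau),
\end{equation}
with $P_j$ homogeneous of degree $j$ in $\tau$. Let $\|P_j(\omega)\|$ be the supremum over $|\tau|\le1$. The function
\[
h_N(\omega)=\max_{2\le j\le N}\frac{\log^+\|P_j(\omega)\|}{j-3/2}
\]
is plurisubharmonic and increases with $N$.

\begin{lem}\label{lem:change}
Let $A\ge2$, and let $\Psi$ be biholomorphic on the ball of radius $1/A$ about $(\omega_0,0,0)$, with $\|D\Psi^{\pm1}\|\le A$. Suppose that $\Psi$ preserves the axis, sends the center to $(\omega_0',0,0)$, and sends~\eqref{eq:graph} to a manifold of the same form with coefficients $P'_j$. Let $\kappa=\|(\partial\tau'/\partial\tau)^{-1}\|$ at the center. Suppose $Q\ge C\log A$, for a large absolute constant $C$, and $Q\ge h_N$ on $|\omega-\omega_0|\le1/A$. Then
\[
\|P_j'(\omega_0')\|\le16A^3(4\kappa e^Q)^{j-3/2}\qquad(2\le j\le N).
\]
\end{lem}

\begin{proof}
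Put $r=e^{-Q}/2$. Truncate~\eqref{eq:graph} at degree $N$, and consider it over $|\tau|\le r$, $|\omega-\omega_0|\le A^3r$. There $|\nn|\le e^{-3Q/2}$. On this graph, $\Psi$ differs by at most $2Ae^{-3Q/2}$ from its affine part on the plane $\nn=0$, which it preserves. By Rouch\'e's theorem the image contains a holomorphic graph over $\omega'=\omega_0'$, $|\tau'|\le r/(2\kappa)$, on which $|\nn'|\le2Ae^{-3Q/2}$. Its Taylor coefficients up to degree $N$ are the $P'_j(\omega_0')$. Now use Cauchy's inequality and $\kappa\le A$.
\end{proof}

\begin{prop}\label{prop:converge}
For almost every $x$, the germ of $\widehat S_x$ at $x$ converges.
\end{prop}

\begin{proof}
Choose real-analytic coordinates $\omega$ on the local leaves, depending measurably on the atom of $\eta$. There is a ball $B$, with real center, such that $x\in B$ and $6B\subset U_x$ for a set $\Lambda$ of $x$ of positive measure. By Proposition~\ref{prop:formal}, the restriction of $\widehat S_x$ to $6B$ depends only on $\eta(x)$, for $x\in\Lambda$. After shrinking $B$ and $\Lambda$ we may assume the following:
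\begin{itemize}
\item $\widehat S_x$ has the form~\eqref{eq:graph} over $6B$, in uniformly bounded coordinates depending only on $\eta(x)$;
\item the conditionals of $\nu|_\Lambda$ on the atoms of $\eta$ have uniformly bounded densities.
\end{itemize}

Let $T_\Lambda$ be the induced map and $R_n$ the flow time of $n$ returns to $\Lambda$, which is integrable. All integrals below are over $\Lambda$, with normalized measure. Write $h_N(x)$ for the value of $h_N$ at $x$, and $h_N^{(i)}(x)$ for its supremum over $iB$. We use twice the fact that a coboundary with integrable positive part has integral zero.

Inverse branches contract the leaves by $2^{-n}$. So for some fixed $n_0$, the ball $5B$ at $T_\Lambda^{n_0}x$ pulls back into the ball $\frac32B$ at $x$. Lemma~\ref{lem:change}, with $A=e^{CR_{n_0}}$, gives $h_N^{(5)}\circ T_\Lambda^{n_0}\le h_N^{(2)}+CR_{n_0}$. Hence
\begin{equation}\label{eq:doubling}
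\int\bigl(h_N^{(5)}-h_N^{(2)}\bigr)\le C\quad\text{for all }N.
\end{equation}

The real points of $B$ form a non-pluripolar set. By the two-constants theorem, some real point of $B$ satisfies $h_N^{(5)}-h_N\le C(h_N^{(5)}-h_N^{(2)})$. Apply the Riesz representation on the complexified real lines through that point, and integrate in polar coordinates. This gives the same bound, with another constant, for the mean of $h_N^{(5)}-h_N$ over the real points of $B$. By~\eqref{eq:doubling} and the bound on the densities,
\[
\int\bigl(h_N^{(5)}(x)-h_N(x)\bigr)\le C_1\quad\text{for all }N.
\]

Now fix any $n$, and apply Lemma~\ref{lem:change} to the inverse branch from $T_\Lambda^nx$ to $x$. It gives $h_N(x)-h_N^{(5)}(T_\Lambda^nx)\le CR_n(x)$. So $h_N^{(5)}-h_N^{(5)}\circ T_\Lambda^n$ has integral zero, and
\begin{equation}\label{eq:lower}
\int\bigl(h_N(x)-h_N^{(5)}(T_\Lambda^nx)\bigr)\ge-C_1 .
\end{equation}
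In this application $\kappa\le C2^{-n}$, because $T\widehat S=T\V\oplus TL$ and $TL$ lies in the stable direction.

Suppose that $h_N^{(5)}\to\infty$ almost everywhere on $\Lambda$. The factor $16A^3$ in the lemma is negligible for large degrees $j$, and each fixed degree contributes a bounded amount to $h_N(x)$. Therefore
\[
\limsup_{N\to\infty}\bigl(h_N(x)-h_N^{(5)}(T_\Lambda^nx)\bigr)\le\log(4\kappa)\le C-n\log2 .
\]
By Fatou's lemma this contradicts~\eqref{eq:lower} for large $n$. So $h_N^{(5)}$ stays bounded on a set of positive measure, and $\widehat S_x$ converges there. Equivariance and ergodicity finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $S_x$ be the complex submanifold defined by $\widehat S_x$ near $x$. It is invariant under conjugation, because the $L(z)$ are.

We first show that $\V(y)\subset S_x$ near $x$, for almost every $y\in\zeta_{n_1}(x)$ and some $n_1=n_1(x)$. Let $\phi$ be a defining map of $S_x$. By Lemma~\ref{lem:unique}, for each $j$ the $j$-jet of $\omega\mapsto\phi(\Gamma(X,\omega))$ at the parameter of $X\cap\sigma_x$ is a flat function of $X$. Apply~\eqref{eq:flat} to this function at $T^nx$, along returns to a set where all constants are uniform. Since $T^ny\in\zeta_n(T^nx)$, the $j$-jet of $\V(T^ny)$ at $T^ny$ is within $Ce^{-Qn}$ of a jet contained in $S_{T^nx}$.

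Pulling back by $n$ steps distorts $j$-jets by at most $e^{C_jn}$, by Proposition~\ref{prop:model}(c). It takes $S_{T^nx}$ to $S_x$ near $y$, by analytic continuation along $L(x)$. Taking $Q>C_j$ and $n\to\infty$, we find that $\V(y)$ is tangent to $S_x$ at $y$ to every order. The claim follows by analyticity.

Next choose a linear map $P$ on $\C^{p+k}$ which restricts to an isomorphism $T_x\V\to\C^{\dim\V}$, and put $N_z=\{P(v-\sigma_z(s))=0\}$. The manifold $N_x$ is transverse to $\V(x)$, and hence to $S_x$. For typical $z\in\eta_n(x)$ with $n$ large, $N_z\cap S_x$ is therefore a connected $l$-dimensional manifold in a fixed neighborhood of $x$. It contains the germ $L(z)$, so it lies in $\sigma_z$ by analytic continuation. For typical $y\in\zeta_n(x)$, the leaf $\V(y)$ meets $N_z$ near $x$, by transversality. The point of intersection lies in $S_x$, and hence on $\sigma_z$. It is thus the real point $X(y)\cap\sigma_z$, which tends to $x$ as $n\to\infty$.

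Finally, flow a typical $x\in M$ to a point $\bar x\in K$. The atoms of $\zeta_n$ and $\eta_n$ form countable partitions of the local leaves. By martingale convergence, for each $n$ the $\PP_{x,t}$-probability that $y$ and $z$ flow into $\zeta_n(\bar x)$ and $\eta_n(\bar x)$ tends to $1$. This proves (2). For (3), take the local flow saturation of the real points of $S_{\bar x}$. Part (1) was proved in \S\ref{sec:cond}.\qed

\section{Examples in the smooth category}\label{sec:example}

We prove Theorem~\ref{thm:example}. The notation is independent of the preceding sections.

\subsection{The flow}
Let $A=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ act on $\mathbb T^2$. Its expanding eigenvalue is $\gamma=(1+\sqrt5)/2<2$. Write $(1,0)=e_u-e_s$ with $e_u,e_s$ unstable and stable eigenvectors. They have the same class $e\in\mathbb T^2$, and $\dist(A^ne,0)\le C\gamma^{-|n|}$. For a smooth function $\tau$ on $[-1,1]$ consider
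\[
f(u,s,\theta)=\bigl(2u-\operatorname{sgn}u,\ \tfrac14s+\tfrac12\operatorname{sgn}u,\ A\theta+\tau(s)e_u\bigr),\qquad0<|u|\le1 .
\]

We realize $f$ as a return map by a variant of the geometric Lorenz construction~\cite{GW}. On $[-2,2]\times[-1,1]^2\times\mathbb T^2$, with coordinates $(u,r,s,\theta)$, take the vector field $u\partial_u-r\partial_r$. The orbit of $(u,1,s,\theta)$ exits after time $\log(2/|u|)$, with $r=|u|/2$. Attach two flow boxes which join the windows $\{u=\pm2,\ -0.1\le r\le0.6\}$ to the face $r=1$ by the maps
\[
(r,s,\theta)\mapsto\bigl(\pm(4r-1),\ \tfrac14s\pm\tfrac12,\ A\theta+\tau(s)e_u\bigr).
\]
These have disjoint images. The complete orbits of $f$ suspend to a relatively compact subset of the interior. Cut the vector field off near the boundary, round the corners and take the double. The result is a $C^\infty$ flow on a closed $5$-manifold, with return map $f$ and a return time which is Lebesgue integrable in $u$.

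\subsection{The measure}
Code $(u,s)$ by $\omega\in\{0,1\}^{\mathbb Z}$, so that $(\omega_n)_{n\ge0}$ gives $u$ and $(\omega_n)_{n<0}$ gives $s$. Let $S$ be the shift, with the uniform Bernoulli measure. For $j\ge10$ put $\ell_j=4^j$ and $N_j=w_j\ell_j$. Here the $w_j$ are nondecreasing positive integers which tend to infinity so slowly that $w_j=o(\inf_{t\ge2^j}\vartheta(t)/t)$. Let $M_j(\omega)$ be the indicator of the event $\omega_{-j}\cdots\omega_{-1}=10\cdots0$, and set
\[
\chi_j(\omega)=\omega_{-\ell_j}M_j(\omega),\qquad\tau=\sum_j\gamma^{-N_j}\chi_j .
\]
As a function of $s$, each $\chi_j$ has a smooth extension with $C^i$ norm $O_i(4^{i\ell_j})$. Since $w_j\to\infty$, the function $\tau$ is $C^\infty$.

Since $\sum_j\mathbb E\chi_j<\infty$, the series
\[
G(\omega)=\sum_j\sum_{n<0}\chi_j(S^n\omega)A^{-n-1-N_j}e
\]
converges almost surely in $\mathbb T^2$. It depends only on the past and satisfies $G\circ S=AG+\tau e_u$. Let $\mu$ be the suspension of the Bernoulli measure on the graph $\theta=G(\omega)$.

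The exponents of $f$ are $\log2$, $\pm\log\gamma$ and $-\log4$. So Assumptions~\ref{assm} hold, and the spectrum is simple. The local fast unstable leaves of $f$ are the segments on which $s$ and $\theta$ are constant. The conditional measure on a local unstable leaf is Lebesgue measure on one such segment. Hence $\mu$ is a generalized $u$-Gibbs state and is not SRB.

\subsection{Stable conditionals}
Let $s_n$ be the $s$-coordinate of the $n$-th iterate, and put $\psi(u,s)=\sum_{n\ge0}\gamma^{-n-1}\tau(s_n)$. This function is uniformly Lipschitz in $s$, and $\theta+\psi e_u$ evolves by $A$. So the local stable leaves are obtained by fixing $u$ and the $e_u$-coordinate of $\theta+\psi e_u$. On the graph of $G$,
\[
\theta+\psi e_u=\sum_{m\in\mathbb Z}d_mA^{-m-1}e,\qquad d_m=\sum_j\chi_j(S^{m-N_j}\omega).
\]
Let $\mathcal F'$ be the partition by $u$ and the real number $\sum_{m\ge0}d_m\gamma^{-m-1}$. Its atoms lie in stable leaves, and each leaf contains countably many of them. It is refined by the partition $\mathcal F$ according to the future of the process $b_n=(\omega_n,d_n)$.

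This process has finite entropy, since $\mathbb Ed_0<\infty$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, almost every point lies, for some $m$, in the set $\Omega_m$ where
\[
\PP(b_{[-n,0)}\mid\mathcal F)\le e^{n/16}\,\PP(b_{[-n,0)})\quad\text{for all }n\ge m .
\]
A uniform word of length $n$ differs from a given word in at most $n/4$ places with probability at most $e^{-n/8}$. So for $n\ge m$, the points of $\Omega_m$ whose word $\omega_{[-n,0)}$ does so have conditional measure at most $e^{-n/16}$ on each atom of $\mathcal F$. The same then holds for $\mathcal F'$.

Fix a typical $x$, and identify nearby points with their next crossings of the section. By martingale convergence, $x$ is a density point of $\Omega_m\cap\mathcal F'(x)$ in its stable leaf, for some $m$. Since the entropy is finite, $(g_t\xi^s)(x)$ has leafwise measure at least $e^{-Ct}$ for large $t$. Let $j=j(t)$ be minimal with $\ell_j\ge C't$, for a large constant $C'$. We conclude that, with $\PP_{x,t}$-probability tending to $1$,
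\begin{equation}\label{eq:hamming}
\omega(x)\text{ and }\omega(y)\text{ differ in at least $\ell_j/8$ places of }[-\ell_j/2,0).
\end{equation}

\subsection{Non-integrability}
The point $z$ has the same $s$ and $\theta$ as $x$. From the description of the leaves, $D(y,z)\ge c(x)|\Delta(u(z))|$, where
\[
\Delta(u)=\mathrm{const}(x,y)+\psi(u,s(y))-\psi(u,s(x)).
\]
Fix $y$ satisfying~\eqref{eq:hamming}. Fix the first $\ell_j/4$ digits of $u$, and choose the others uniformly. The terms of $\Delta$ which come from $\chi_i$ with $i<j$ are then constant. Those with $i>j$ contribute $O(\gamma^{-N_{j+1}})$, and $N_{j+1}\ge N_j+3\ell_j$. Therefore
\[
\Delta=\mathrm{const}+\gamma^{-N_j}\sum_{\ell_j/4<n<\ell_j}\gamma^{-n-1}\epsilon_nM_j(S^n\omega(z))+O(\gamma^{-N_j-3\ell_j}),
\]
where $\epsilon_n=\omega_{n-\ell_j}(y)-\omega_{n-\ell_j}(x)$.

Call the family of values $M_j(S^n\omega(z))$, over the $n$ in the sum with $\epsilon_n\ne0$, a \emph{pattern}. Occurrences of the word $10\cdots0$ are at least $j$ apart. So if two patterns first differ at $n$, their sums differ by at least
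\[
\gamma^{-n-1}\Bigl(1-\gamma^{-1}-2\sum_{i\ge1}\gamma^{-ij}\Bigr)\ge\tfrac13\gamma^{-\ell_j}.
\]
Hence at most one pattern is compatible with $|\Delta|\le\frac1{10}\gamma^{-N_j-\ell_j}$. By~\eqref{eq:hamming}, a pattern prescribes $M_j$ on at least $\ell_j/(8j)$ disjoint blocks of free digits. Its probability is thus at most
\begin{equation}\label{eq:pattern}
(1-2^{-j})^{\ell_j/(8j)}\le\exp\bigl(-2^j/(8j)\bigr).
\end{equation}

On a set $\mathcal X_0$ of measure close to $1$, the atom of $\xi^\V$ fills a definite proportion of a bounded arc of its leaf, and these arcs shrink uniformly under $g_{-t}$. Suppose $g_tx\in\mathcal X_0$ and $t$ is large. Then the law of $u(z)$ is at most a constant times normalized Lebesgue measure on an interval of length at least $e^{-Ct}$. For $C'$ large, this interval is longer than the dyadic intervals of generation $\ell_j/4$. So~\eqref{eq:pattern} applies to $z$, up to a constant factor. With probability tending to $1$,
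\[
D(y,z)\ge c'(x)\gamma^{-N_j-\ell_j}\ge c'(x)\gamma^{-4C'(w_j+1)t}>e^{-\vartheta(t)} .
\]
The last inequality holds for large $t$ by the choice of $w_j$, since $t\ge2^j$. Egorov's theorem makes the convergence uniform on a large subset $\mathcal X\subset\mathcal X_0$. This proves Theorem~\ref{thm:example}.\qed

\end{document}
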